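\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\ZM}{\mathcal{ZM}}
\newcommand{\pp}{\mathfrak p}
\newcommand{\sw}{\mathsf w}
\newcommand{\sW}{\mathsf W}
\newcommand{\bv}{\mathbf v}

\begin{document}

\title[Complexity of mixing zero-entropy diffeomorphisms]{Mixing zero-entropy diffeomorphisms are as hard to classify as arbitrary automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37A35; Secondary 37A20, 37A25, 37C40, 03E15}
\keywords{Mixing, isomorphism, Kakutani equivalence, Borel reducibility, smooth realization}

\begin{abstract}
Let $M$ be the two-dimensional torus or any closed connected manifold of dimension at least three, with a smooth volume. To every measure-preserving automorphism $S$, ergodic or not, we assign in a Borel way a mixing volume-preserving $C^\infty$ diffeomorphism $f_S$ of $M$ with zero topological entropy. If $S$ and $S'$ are isomorphic, so are $f_S$ and $f_{S'}$. Otherwise $f_S$ and $f_{S'}$ are not even Kakutani equivalent.

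Thus the isomorphism problem for these diffeomorphisms has exactly the Borel complexity of the general isomorphism problem. Both isomorphism and Kakutani equivalence are complete analytic on this class, and both lie strictly above isomorphism of countable graphs. Complete analyticity was proved by Gerber and Kunde on the five-dimensional torus. Dimension two is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Von Neumann asked in 1932 for a classification of measure-preserving transformations. Let $(\Omega,\nu)$ be $[0,1)$ with Lebesgue measure, and let $\mathcal X$ be its group of automorphisms, a Polish space in the weak topology. We write $S\cong T$ if $S$ and $T$ are isomorphic. For ergodic $S$ and $T$ we write $S\sim T$ if they are \emph{Kakutani equivalent}, meaning that they induce isomorphic maps on some sets of positive measure.

There are two kinds of negative answers to von Neumann's question. Hjorth \cite{Hj01} and Foreman and Weiss \cite{FW04} showed that countable structures cannot serve as complete invariants for ergodic automorphisms. Foreman, Rudolph and Weiss \cite{FRW11} showed that the set of isomorphic pairs of ergodic automorphisms is complete analytic, hence not Borel. The second result has been carried over to diffeomorphisms of $\T^2$ \cite{FW22}, to Kakutani equivalence \cite{GK25}, to weakly mixing diffeomorphisms \cite{Ku}, and to K-diffeomorphisms \cite{GKa}.

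The closest earlier work is that of Gerber and Kunde \cite{GKb}. They proved that isomorphism and Kakutani equivalence are complete analytic for mixing zero-entropy diffeomorphisms of $\T^5$. Two of the five dimensions carry the examples of \cite{GK25}, and three carry a mixing flow of Fayad \cite{Fa02}.

We strengthen their theorem in two ways. First, we replace $\T^5$ by $\T^2$ or by any closed connected manifold of dimension at least three. No lower dimension is possible, because a circle diffeomorphism preserving a smooth volume is conjugate to an isometry. Second, we determine how hard the isomorphism problem for these diffeomorphisms is: it is Borel bireducible with isomorphism on all of $\mathcal X$. So every lower bound for the general problem, in terms of Borel reducibility, holds for mixing zero-entropy diffeomorphisms of $\T^2$, and it holds for Kakutani equivalence too. For example, Sabok's conjecture that isomorphism of ergodic automorphisms is a complete orbit equivalence relation (see \cite{Pe}) is equivalent to its restriction to this class.

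The proof has two parts. We first encode an action of an amenable group in a skew product over one fixed cutting and stacking transformation. Skew products of this form are known as Rokhlin cocycle extensions; see \cite{DL05}. Our base combines Feldman's patterns \cite{Fe76}, which let us recover the action from the Kakutani class, with a variant of Ornstein's random spacers \cite{Or72}, which gives mixing. We then realize the skew products smoothly by a version of the method of Anosov and Katok \cite{AK70}. The usual approximation by periodic maps produces rigidity. We approximate instead by twist maps that have many different periods on different annuli.

Wang, Yu and Zhou \cite{WYZ} recently obtained mixing zero-entropy diffeomorphisms of the disc, the sphere and tori by a different version of the Anosov--Katok method. We do not use their results. Our construction does not cover surfaces other than $\T^2$, and for Kakutani equivalence we obtain only a lower bound on the complexity.

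\section{Statements of Main Results}

Throughout, $M$ is either $\T^2$ or a closed connected smooth manifold of dimension at least three, $d=\dim M$, and $\lambda$ is a probability measure on $M$ with a smooth positive density. Let $\ZM(M)$ be the set of mixing elements of $\mathrm{Diff}^\infty(M,\lambda)$ with zero topological entropy. It is Borel in the $C^\infty$ topology.

\begin{thm}\label{main}
\begin{enumerate}
\item[(a)] Isomorphism on $\ZM(M)$ is Borel bireducible with isomorphism on $\mathcal X$. The latter is also Borel reducible to Kakutani equivalence on $\ZM(M)$.
\item[(b)] The sets $\{(f,f')\in\ZM(M)^2:f\cong f'\}$ and $\{(f,f')\in\ZM(M)^2:f\sim f'\}$ are complete analytic, hence not Borel.
\item[(c)] Isomorphism of countable graphs is Borel reducible to each of these two relations, and neither is classifiable by countable structures.
\end{enumerate}
\end{thm}

For a countable group $\Gamma$, let $\mathcal A(\Gamma)\subset\mathcal X^\Gamma$ be the Polish space of its measure-preserving actions on $\Omega$. For actions, $\cong$ denotes conjugacy. Theorem \ref{main} follows from the case $\Gamma=\Z$ of the next result.

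\begin{thm}\label{reduction}
For every countable amenable group $\Gamma$ there is a Borel map $a\mapsto f_a$ from $\mathcal A(\Gamma)$ to $\ZM(M)$ such that
\[
a\cong a'\iff f_a\cong f_{a'}\iff f_a\sim f_{a'}.
\]
\end{thm}

In Subsection \ref{construction} we associate an automorphism $T_a$ to each $a\in\mathcal A(\Gamma)$. The two parts of the proof are as follows.

\begin{thm}\label{auto}
Let $a,a'$ be ergodic. Then $T_a$ is mixing, and:
\begin{enumerate}
\item[(i)] if $a\cong a'$, then $T_a\cong T_{a'}$;
\item[(ii)] if $T_a\sim T_{a'}$, then $a\cong a'$.
\end{enumerate}
\end{thm}

\begin{thm}\label{smooth}
There is a Borel map $\mathcal A(\Gamma)\to\mathrm{Diff}^\infty(M,\lambda)$ whose value at $a$ is isomorphic to $T_a$ and has zero topological entropy.
\end{thm}

\section{Preliminaries}

\subsection{Borel reductions}
A \emph{Borel reduction} of an equivalence relation $E$ to an equivalence relation $F$ is a Borel map $\phi$ with $xEy\iff\phi(x)F\phi(y)$. Two relations are \emph{bireducible} if each reduces to the other. A relation is \emph{classifiable by countable structures} if it reduces to isomorphism of countable graphs.

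\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{reduction}]
An identification of $(M,\lambda)$ with $(\Omega,\nu)$ gives a continuous map $\ZM(M)\to\mathcal X$ that reduces isomorphism to isomorphism. With Theorem \ref{reduction} this proves (a).

Both sets in (b) are analytic; for Kakutani equivalence see \cite[Sect.~3.2]{GKa}. By (a) and \cite{FRW11}, every analytic set is a Borel preimage of each of them. By \cite{Ke97}, completeness under Borel maps implies completeness under continuous maps on zero-dimensional Polish spaces. This proves (b).

The last assertion of (c) follows from (a) and \cite{Hj01}. For the first, we need that graph isomorphism reduces to isomorphism on $\mathcal X$. This is stated in \cite[Theorem 56]{Fo}; here is a short argument. Graph isomorphism reduces to isomorphism of countably infinite torsion-free abelian groups \cite{PS24}. To such a group $A$ assign the map $(x,y)\mapsto(x,x+y)$ on $\widehat A\times\widehat A$. Haar measure on $\widehat A\subset\T^\N$ is non-atomic and depends in a Borel way on $A$, so this gives a Borel map into $\mathcal X$. Almost every character $x$ is injective on $A$. Hence almost every ergodic component has eigenvalue group $x(A)\cong A$, and the map is a reduction.
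\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction} from Theorems \ref{auto} and \ref{smooth}]
Let $S_{\rm fin}$ be the group of finitely supported permutations of $\N$. The group $\Gamma\times S_{\rm fin}$ is amenable. Let $\bar a$ be its action on $\Omega^\N\cong\Omega$ in which $\Gamma$ acts diagonally by $a$ and $S_{\rm fin}$ permutes coordinates. It is ergodic by the Hewitt--Savage law, and $a\cong a'$ implies $\bar a\cong\bar a'$.

Conversely, let $J$ conjugate $\bar a$ to $\bar a'$. The first coordinate of $J$ is invariant under the permutations fixing the first index. By the Hewitt--Savage law it is a function $\phi$ of the first coordinate. Equivariance gives $J=\phi^\N$, and the same applies to $J^{-1}$. So $\phi$ conjugates $a$ to $a'$. Let $f_a$ be the smooth realization of $T_{\bar a}$.
\end{proof}

\subsection{Terminology and parameters}
Write $[m]=\{0,\dots,m-1\}$. A \emph{match} between integer intervals $I,I'$ is the graph of an increasing injection from a subset of $I$ into $I'$.

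Fix an integer $q_0$, large enough for all the inequalities between parameters used below. Put
\[
L_n=\log q_n,\qquad q_{n+1}=q_n^{\lceil L_n^{n+1}\rceil}-1 .
\]
Then
\begin{equation}\label{growth}
\tfrac12L_n^{n+2}\le L_{n+1}\le2L_n^{n+2},\qquad L_n\ge(L_0/2)^{(n+1)!},\qquad L_{n+2}\le q_n^{1/2}.
\end{equation}
Choose primes $\pp_n\in[q_n^6,2q_n^6]$, and for $n\ge1$ set
\begin{gather*}
s_n=4^n,\qquad N_n=q_{n-1},\qquad \Lambda_n=s_n^{2s_{n+1}}q_n^5,\\
k_n=N_n\pp_{n-1}^2\Lambda_n,\qquad \ell_n=\lfloor q_{n+1}/k_n\rfloor .
\end{gather*}
By \eqref{growth}, $q_n^5\le k_n\le q_n^6$. The next lemma provides the heights of our columns. For $n=1$ we take $q_{1,i}=q_1$.

\begin{lem}\label{heights}
For $n\ge2$ there are integers $q_{n,i}$, $i\in[N_n]$, with
\[
q_n\le q_{n,i}\le(1+1/q_{n-1})q_n,\qquad q_{n,i}\equiv-1\pmod{q_{n-1}},
\]
such that for each integer $\tau\in[\ell_{n-1},\ell_n]$ at most $N_n/n$ indices $i$ satisfy $\operatorname{dist}(\tau,q_{n,i}\Z)<\ell_{n-1}$.
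\end{lem}

\begin{proof}
Let $q=q_{n-1}$. By Chebyshev's estimate there are at least $cq_n/(q^2L_n)$ primes $p$ in $(q_n/2q^2,q_n/q^2]$. Since $p>q$ and $pq\le q_n/q$, each has a multiple $h(p)$ satisfying the two displayed conditions.

Call $p$ bad for $\tau$ if it divides some $\tau-k$ with $|k|<\ell_{n-1}$. There are at most $2q_n/q^5$ such numbers $\tau-k$. They lie in $[1,q_{n+1}]$, so each has at most $2L_{n+1}$ prime factors. By \eqref{growth} the proportion of bad primes is at most $1/q$.

Choose $N_n$ of the primes independently and uniformly. The probability that more than $N_n/n$ are bad for $\tau$ is at most $2^{N_n}q^{-N_n/n}\le2^{-N_n}<1/\ell_n$. So some choice works for every $\tau$, and we take the corresponding numbers $h(p)$.
\end{proof}

\subsection{Construction of the automorphisms $T_a$}\label{construction}
An \emph{$n$-word} is indexed by a \emph{type} $i\in[N_n]$ and an element $w=(u,\xi)$ of $W_n=[s_n]\times[\pp_{n-1}]^2$. We call $u$ its \emph{label} and $\xi$ its \emph{key}. Its length is $q_{n,i}$.

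The $(n+1)$-word of type $j$, label $u'$ and key $(\xi_1',\xi_2')$ consists of $k_n$ \emph{runs} of length $\ell_n$, followed by spacers up to length $q_{n+1,j}$. To describe run $l\in[k_n]$, identify $[\pp_{n-1}]^2$ with $[\pp_{n-1}^2]$ and write $l=(i\pp_{n-1}^2+\xi)\Lambda_n+l_0$ with $l_0\in[\Lambda_n]$. Put
\begin{equation}\label{run}
u=\lfloor l_0/s_n^{2u'}\rfloor\bmod s_n,\qquad o_l=\big((\xi_1'+l\xi_2')\bmod\pp_n\big)\bmod q_{n,i}.
\end{equation}
The run consists of $o_l$ spacers, then $\lfloor\ell_n/q_{n,i}\rfloor-1$ copies of the $n$-word $(i,u,\xi)$, then spacers. The $\Lambda_n$ runs with given $(i,\xi)$ form a \emph{segment}. Along a segment the labels follow a Feldman pattern whose speed is set by $u'$. Note that
\begin{enumerate}
\item[(U)] the number of copies of an $n$-word in an $(n+1)$-word depends only on $n$ and the type of the $n$-word.
\end{enumerate}

New spacers fill a proportion $O(1/q_n)$ of each $(n+1)$-word. Cutting and stacking therefore gives an automorphism $T$ of a probability space $Z$, with one column for each $n$-word. The width of an $n$-column is the number in (U) times the total width of the $(n+1)$-columns. So widths depend only on types, and the masses of the $n$-columns agree up to factors $1+O(q_n/\ell_n)$. The unions $Y_n$ of the $n$-columns increase, $Z\setminus Y_n$ has measure $O(1/q_n)$, and the levels generate the $\sigma$-algebra. An \emph{$n$-block} is a passage of an orbit through an $n$-column. Almost surely, two points on one orbit lie in the same $n$-block for all large $n$. For $z\in Y_n$, let $u_n(z)$ be the label of its column.

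Given maps $g_n:[s_n]\to\Gamma$, define for $z\in Y_n$
\[
G_n(z)=g_m(u_m(z))\cdots g_{n-1}(u_{n-1}(z)),
\]
where $m$ is least with $z\in Y_m$. Both $G_n$ and $G_{n+1}$ are constant on each level of an $n$-column. The set $\Gamma_n$ of values of $G_n$ has at most $2^{n^2}$ elements.

Let $\sigma_n$ be the law of $g_n(u)$ for uniform $u$, and let $\Delta_k$ be finite sets increasing to $\Gamma$. We choose the $g_n$ so that, along a sequence $n_k\to\infty$,
\begin{equation}\label{folner}
\|h\sigma_{n_k}-\sigma_{n_k}\|_1<1/k\quad\text{for all }h\in\Delta_k^{-1}\Gamma_{n_k},
\end{equation}
and $g_n\equiv1$ for all other $n$. This is possible because $\Gamma_n$ does not change while $g_n\equiv1$. We first pick a F\o lner set, and then take $n_k$ so large that $\sigma_{n_k}$ can approximate the uniform measure on it.

Let $\gamma(z)=G_n(Tz)G_n(z)^{-1}$ for any $n$ such that $z$ and $Tz$ lie in one $n$-block. This does not depend on $n$. On $X=Z\times\Omega$, with the product measure $\mu$, define
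\[
T_a(z,\omega)=(Tz,a(\gamma(z))\omega).
\]
We regard $Y_n,u_n,G_n$ as defined on $X$ as well. For $x=(z,\omega)\in Y_n$ put $\omega_n(x)=a(G_n(z))^{-1}\omega$. This variable has law $\nu$, is independent of $z$, is constant along $n$-blocks, and satisfies
\begin{equation}\label{frame}
\omega_n=a(g_n(u_n))\,\omega_{n+1}.
\end{equation}

\section{Proof of Theorem \ref{auto}}

Statement (i) is immediate: if $J$ conjugates $a$ to $a'$, then $\mathrm{id}\times J$ conjugates $T_a$ to $T_{a'}$.

\subsection{Obtaining the mixing property}
It is well known that amenable groups admit ergodic cocycles. We check that $\gamma$ is one.

\begin{lem}\label{cocycle}
Let $\Gamma$ act by Borel maps on a standard Borel space $B$, and let $J:Z\to B$ be measurable with $J(Tz)=\gamma(z)J(z)$ a.e. Then $J$ is a.e.\ equal to a single fixed point of $\Gamma$. In particular, $T_a$ is ergodic if $a$ is.
\end{lem}

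\begin{proof}
The map $(z,g)\mapsto g^{-1}J(z)$ is invariant under $(z,g)\mapsto(Tz,\gamma(z)g)$. So it suffices to show that every invariant $F:Z\times\Gamma\to[0,1]$ is constant.

The function $F(z,G_n(z)g)$ is constant along $n$-blocks. Let $\varphi_n(g)$ be its average over the union of the bases of the $n$-columns. By (U), the average of $F(z,G_{n+1}(z)g)$ over any level of an $n$-column is $\varphi_{n+1}(g)$. This has two consequences. First,
\[
\varphi_n(g)=\sum_h\sigma_n(h)\varphi_{n+1}(h^{-1}g).
\]
Second, the average of $F(\cdot,g)$ over the level of an $(n-1)$-column containing $z$ is $\varphi_n(G_n(z)^{-1}g)$. For $n=n_k$ and $g\in\Delta_k$, this is within $1/k$ of $\varphi_{n_k}(1)$, by the first formula and \eqref{folner}. Martingale convergence gives $F(z,g)=\lim_k\varphi_{n_k}(1)$ a.e.

For the last statement, let $J(z)$ be the section over $z$ of a $T_a$-invariant set, viewed in the measure algebra of $\Omega$.
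\end{proof}

\begin{prop}
If $a$ is ergodic, then $T_a$ is mixing.
\end{prop}

\begin{proof}
Let $F,F':X\to[-1,1]$ have mean zero, vanish off $Y_m$, and depend only on $\omega$ and the level in the $m$-columns. By density it suffices to show that $\int F\cdot F'\circ T_a^\tau\,d\mu\to0$ as $\tau\to\infty$.

For $n>m$, write $F=F_n(i,w,t,\omega_n)$ at level $t$ of the column $(i,w)$, and likewise for $F'$. By (U) and \eqref{frame}, the sum $\bar F_n(\omega)=\sum_tF'_n(i,w,t,\omega)$ does not depend on $(i,w)$. Comparison with Birkhoff averages of a fixed large length and the ergodic theorem give $\|\bar F_n\|_{L^1(\nu)}=o(q_n)$.

Call a position $t$ in an $(n+1)$-word \emph{interior} if $t<k_n\ell_n$ and $\operatorname{dist}(t,\ell_n\Z)\ge3q_n$. Such a position always lies in an $n$-word, and the other positions have total measure $o(1)$. We claim that for interior $t,t'$ in different runs $l,l'$,
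\begin{equation}\label{decor}
\frac1{|W_{n+1}|}\sum_{w}\int F_{n+1}(j,w,t,\omega)F'_{n+1}(j,w,t',\omega)\,d\nu(\omega)=o(1),
\end{equation}
uniformly in $j,t,t'$. Fix $\omega$ and the label of $w$. This fixes the $n$-words and the values of $\omega_n$ in both runs. As the key varies, $\xi_1'+l\xi_2'$ and $\xi_1'+l'\xi_2'$ are independent and uniform modulo $\pp_n$. The first factor in \eqref{decor} depends only on the first of them. Averaging over the second makes the position of $t'$ within its $n$-word uniform, up to an error $O(q_n/\pp_n)$. So \eqref{decor} is bounded by $\|\bar F_n\|_1/q_n+O(q_n/\pp_n)$, proving the claim.

Now let $\ell_{n-1}\le\tau<\ell_n$. Discarding measure $o(1)$, consider only points $x\in Y_{n+1}$ whose position $t$ is such that $t$ and $t+\tau$ are interior. Those $t$ for which the two positions lie in different runs contribute $o(1)$, by \eqref{decor}.

For the remaining points, $x$ and $T_a^\tau x$ have the same $n$-word $(i,w)$ and the same $\omega_n$. Their positions in that word are $t_0$ and $t_0+\tau\bmod q_{n,i}$. The condition defining these points involves only $t\bmod\ell_n$, and $o_l$ has the same law for all runs of type $i$. Hence, on this set and given $(i,t_0)$, the index $w$ is uniform in $W_n$.

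Discard the types that are exceptional for $\tau$ in Lemma \ref{heights}. Also discard the pairs $(i,t_0)$ for which one of the two positions is not interior in the $n$-word. Since $T_a$ preserves $\mu$, we lose measure $o(1)$. For all other pairs the two positions differ by at least $\ell_{n-1}$, so they lie in different runs of the $n$-word. Now \eqref{decor} applies with $n-1$ in place of $n$.
\end{proof}

\subsection{Recovering the action from the Kakutani class}
For $x\in Y_n$ in the column $(i,w)$, put $\bv_n(x)=(i,w,\omega_n(x))$. An equation involving $u_n$ or $\bv_n$ includes the assertion that both sides are defined. The following is a form of Feldman's estimate. Allowing an arbitrary code on one side is the idea of the Coding Lemma of \cite{GK25}.

\begin{lem}\label{match}
Let $(x_t)$ and $(x'_t)$ be orbits of $T_a$ and $T_{a'}$, and let $\phi$ be any function with values in $[s_n]$. In any match between intervals $I,I'$, the number of pairs $(t,t')$ with
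\[
\phi(\bv_n(x_t))=u_n(x'_{t'})\quad\text{and}\quad u_{n+1}(x_t)\ne u_{n+1}(x'_{t'})
\]
is at most $12\cdot2^{-n}(|I|+|I'|+q_{n+1})$.
\end{lem}

\begin{proof}
Write $s=s_n$, $\ell=\ell_n$, and let $D=\Lambda_n\ell\le q_{n+1}$ be the length of a segment. Group the pairs in question according to the two segments containing them. By monotonicity there are at most $(|I|+|I'|)/D+4$ groups, and the intervals $J\subset I$, $J'\subset I'$ spanned by different groups are disjoint.

Fix a group, with $(n+1)$-labels $u\ne u'$. In the first segment the labels of the runs are constant on stretches of length $\ell s^{2u}$, and they cycle through $[s]$ with period $\ell s^{2u+1}\le D/s$. The same holds in the second segment with $u'$. By \eqref{frame}, in the first segment $\phi(\bv_n)=\phi_0(u_n)$ for some $\phi_0:[s]\to[s]$.

Suppose $u>u'$. The interval $J$ meets at most $|J|/(\ell s^{2u})+2$ stretches. The partners of one stretch span an interval $J''\subset J'$ and all have the same label, so there are at most $|J''|/s+\ell s^{2u'+1}$ of them. The group therefore has at most $(|J|+|J'|+2D)/s$ pairs.

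Suppose $u<u'$. Call a label popular if it has at least $\sqrt s$ preimages under $\phi_0$. At most $\sqrt s$ labels are popular, and they occupy at most $|J'|/\sqrt s+D/s$ positions of $J'$. The partners of a stretch of $J'$ with an unpopular label span an interval $J''\subset J$, and there are at most $|J''|/\sqrt s+\ell s^{2u+1}$ of them. Summing over stretches gives at most $|J|/\sqrt s+(|J'|+2D)/s$.

In both cases the group has at most $(2|J|+2|J'|+3D)/\sqrt s$ pairs. Now sum over the groups.
\end{proof}

\begin{prop}\label{labels}
Let $a,a'$ be ergodic, and let $\Phi:A\to A'$ be an isomorphism between the induced maps $(T_a)_A$ and $(T_{a'})_{A'}$. For a.e.\ $x\in A$ we have $u_n(\Phi x)=u_n(x)$ for all large $n$.
\end{prop}

\begin{proof}
Constants $C$ may depend on $\mu(A)$ and $\mu(A')$. The first $k$ returns of $x$ to $A$ and of $\Phi x$ to $A'$ form a match between intervals of lengths asymptotic to $k/\mu(A)$ and $k/\mu(A')$. By Lemma \ref{match} and the ergodic theorem, for every measurable $\phi$,
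\begin{equation}\label{up}
\mu\{x\in A:\phi(\bv_n(x))=u_n(\Phi x),\ u_{n+1}(x)\ne u_{n+1}(\Phi x)\}\le C2^{-n}.
\end{equation}
We claim that for every large $n$ there is a $\phi_n$ with
\begin{equation}\label{predict}
\mu\{x\in A:\phi_n(\bv_n(x))=u_n(\Phi x)\}\ge\mu(A)/3.
\end{equation}

Choose $x$ at random in $Y_n$ and write $x=T_a^ty$, where $y$ begins its $n$-block. Choose $\tilde y$ independently in the base of the same column, with the same $\Omega$-coordinate as $y$. Put $\tilde x=T_a^t\tilde y$. Given the level and the $\Omega$-coordinate, $x$ and $\tilde x$ are independent with the same law. These data generate the $\sigma$-algebra as $n\to\infty$. So any fixed finite-valued measurable function agrees at $x$ and $\tilde x$ with probability tending to one. Thus, for fixed large $m$ and all large $n$,
\[
\mathbb P\big(x,\tilde x\in A,\ u_m(\Phi x)=u_m(\Phi\tilde x)\big)\ge\tfrac34\mu(A).
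\]

The map $\Phi$ sends the points of $A$ in the block of $y$, in order, into an orbit interval. Its length $R(y)$ is at most the sum of the return times to $A'$ of their images. By Kac's formula, $\mathbb E R(y)\le Cq_n$. Given $y$ and $\tilde y$, the times $t$ at which both blocks are in $A$ define a match between the two image intervals. Apply Lemma \ref{match} to these two $T_{a'}$-orbits at stage $k\in[m,n)$, with $\phi(\bv_k)=u_k$. It shows that, with probability at least $1-C2^{-k}$, agreement of $u_k$ at $\Phi x$ and $\Phi\tilde x$ implies agreement of $u_{k+1}$. If $m$ was chosen large enough, then
\[
\mathbb P\big(x,\tilde x\in A,\ u_n(\Phi x)=u_n(\Phi\tilde x)\big)\ge\tfrac23\mu(A).
\]

Take the first point of $A$ in the block of $\tilde y$, and let $\hat u(\tilde y)$ be the label of the run of $n$-words containing its image (or $0$ if there is none). Since $\mathbb E R(\tilde y)=o(\ell_n)$, the probability that $\tilde x\in A$ and $\Phi\tilde x$ is not in that run tends to zero. Hence
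\[
\mathbb P\big(x\in A,\ u_n(\Phi x)=\hat u(\tilde y)\big)\ge\mu(A)/2
\]
for large $n$. Given $\bv_n(x)$, the point $\tilde y$ is independent of $x$. So \eqref{predict} holds if $\phi_n(\bv)$ is a label $u$ that maximizes the conditional probability of $\{x\in A,\ u_n(\Phi x)=u\}$ given $\bv_n=\bv$.

By \eqref{up} and \eqref{predict}, the sets $E_n=\{x\in A:u_n(x)=u_n(\Phi x)\}$ have measure at least $\mu(A)/4$ for large $n$. By \eqref{up} with $\phi(\bv_n)=u_n$, we have $\sum\mu(E_n\setminus E_{n+1})<\infty$. Therefore $\liminf E_n$ has positive measure. It is invariant under the ergodic map $(T_a)_A$, so it has full measure in $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{auto}(ii)]
Let $\Phi$ be as above. For a.e.\ $x=(z,\omega)\in X$, choose $x^*\in A$ on its orbit and put
\[
J_z(\omega)=a'(G_n(z))\,\omega_n(\Phi x^*)\qquad(n\text{ large}).
\]
By Proposition \ref{labels} and \eqref{frame}, this is eventually independent of $n$. It is independent of $x^*$, because any two images eventually share an $n$-block. Consequently
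\[
J_{Tz}=a'(\gamma(z))\circ J_z\circ a(\gamma(z))^{-1}.
\]
Apply Lemma \ref{cocycle} to the Polish space of measurable maps $\Omega\to\Omega$ modulo null sets. We find that $J_z$ is a.e.\ a single map $J$ with $J\circ a(g)=a'(g)\circ J$ for all $g$. Thus $\omega_n(\Phi x)=J(\omega_n(x))$ for a.e.\ $x\in A$ and all large $n$.

Let $N\subset\Omega$ be an $a'$-invariant null set. The last identity shows that the $a$-invariant set $J^{-1}N$ is not conull, so it is null. Hence $J_*\nu\ll\nu$, and $J_*\nu=\nu$ by ergodicity of $a'$. In the same way $\Phi^{-1}$ yields a measure-preserving equivariant map $J'$ with $\omega_n(x)=J'(\omega_n(\Phi x))$ for large $n$. The invariant sets $\{J'J=\mathrm{id}\}$ and $\{JJ'=\mathrm{id}\}$ have positive measure, hence full measure. So $J$ conjugates $a$ to $a'$.
\end{proof}

\section{Smooth Realization}

This section proves Theorem \ref{smooth}. All objects come in sequences indexed by $n$, and constants never depend on $n$. We use the following terms.
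\begin{itemize}
\item Errors are \emph{negligible} if they are summable in $n$. Sets are negligible if their measures are. Laws are compared in total variation.
\item A number is \emph{$n$-tame} if it is at most $\exp(L_n^C)$. A smooth map is $n$-tame if each of its $C^k$ norms is, with $C$ depending on $k$.
\item Two maps are \emph{$n$-close} if each $C^k$ distance between them is at most $1/q_{n+1}$ times an $n$-tame number. By \eqref{growth} such a distance is eventually below $q_{n+1}^{-1/2}$.
\item A finite-valued map is \emph{$n$-regular} if it is constant on the $\rho_n$-ball around each point outside a negligible set, where $1/\rho_n$ is $n$-tame.
\end{itemize}
Taking all norms to be at least one, we have
\begin{equation}\label{chain}
\|F\circ G\|_{C^k}\le C_k\|F\|_{C^k}\|G\|_{C^k}^k .
\end{equation}
Our diffeomorphisms and embeddings have Jacobians bounded away from zero, so the norms of their inverses are polynomially bounded in their own norms. Conjugation by an $n$-tame map preserves $n$-closeness of $n$-tame maps.

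Put $\delta_n=2^{-n}\delta_0$, where $\delta_0$ is a small constant fixed before $q_0$. Then $1/\delta_n\le L_n$. All cutoff functions are built from rescalings of a fixed one.

\subsection{Finite models of $T_a$}
Let $\mathcal D_n$ be the partition of $\Omega$ into $2^n$ equal intervals, and let $K_n=2^{2^{3n^2}}$. We define partitions $\mathcal P_n:\Omega\to[K_n]$ into sets of equal measure, starting with intervals for $n=1$. Given $\mathcal P_n$, the partition
\[
\mathcal Q=\bigvee_{u\in[s_n]}a(g_n(u))^{-1}\mathcal P_n\ \vee\bigvee_{g\in\Gamma_{n+1}}a(g)^{-1}\mathcal D_{n+1}
\]
has at most $2^{-n}K_{n+1}$ atoms. Order $\Omega$ first by these atoms, lexicographically, and then by the usual order. Cut it into $K_{n+1}$ consecutive sets of equal measure to get $\mathcal P_{n+1}$. Those not contained in an atom of $\mathcal Q$ have total measure at most $2^{-n}$.

Assign to each atom of $\mathcal P_{n+1}$ the first atom of $\mathcal Q$ that it meets in positive measure. This gives maps $\varsigma_{n,u}:[K_{n+1}]\to[K_n]$ with
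\begin{equation}\label{table}
\mathcal P_n\circ a(g_n(u))=\varsigma_{n,u}\circ\mathcal P_{n+1}\quad\text{outside a set of measure }2^{-n}.
\end{equation}
By induction, $\mathcal P_n$ and $\varsigma_{n,u}$ are Borel functions of $a$.

Call the elements of $\sW_n=W_n\times[K_n]$ \emph{names}. By \eqref{growth}, $|\sW_{n+1}|$ is $n$-tame. A \emph{state} at stage $n$ is a triple $(i,\sw,t)$ with $i\in[N_n]$, $\sw\in\sW_n$, $t\in\Z/q_{n,i}\Z$, or the symbol $*$. Adding $1$ to a state increases $t$ and fixes $*$. Let $\mathsf m_n$ give the triple $(i,\sw,t)$ mass $(N_n|\sW_n|q_{n,i})^{-1}$. A point $x\in X$ at level $t$ of the column $(i,w)$ has the state
\[
\zeta_n(x)=\big(i,(w,\mathcal P_n(\omega_n(x))),t\big),
\]
and $\zeta_n=*$ off $Y_n$.

Consider a state $(j,\sw,t)$ at stage $n+1$, with $\sw=(u',\xi',k)$ and $0\le t<k_n\ell_n$. Let $l=\lfloor t/\ell_n\rfloor$, and let $i,u,\xi,o_l$ be as in \eqref{run}. Put $\bar\sw(\sw,l)=(u,\xi,\varsigma_{n,u}(k))$ and $\bar o(\sw,l)=l\ell_n+o_l$, and define
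\[
\pi_n(j,\sw,t)=\pi_n(\sw,t)=\big(i,\bar\sw(\sw,l),t-\bar o(\sw,l)\big).
\]
Let $\pi_n=*$ on all other states. By \eqref{table}, if $\sw$ is uniform and $l$ is uniform among the runs of type $i$, then $\bar\sw(\sw,l)$ is within $2^{-n}$ of uniform. The construction gives:
\begin{enumerate}
\item[(S1)] $\pi_n\zeta_{n+1}=\zeta_n$ outside a negligible set.
\item[(S2)] The distance between the law of $\zeta_n$ and $\mathsf m_n$ tends to zero.
\item[(S3)] $\zeta_n\circ T_a=\zeta_n+1$ outside sets whose measures tend to zero.
\item[(S4)] Every measurable set is approximated in measure, as $n\to\infty$, by unions of level sets of $\zeta_n$.
\end{enumerate}
For (S4), note that $\zeta_n$ determines the level of $z$ and, off a small set, the atom of $\mathcal D_n$ containing $\omega=a(G_n(z))\omega_n$.

The next lemma is a version of the isomorphism criterion of \cite{AK70}.

\begin{lem}\label{criterion}
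If an automorphism $f$ of $(M,\lambda)$ and state-valued maps $\eta_n$ satisfy {\rm(S1)--(S4)} in place of $T_a$ and $\zeta_n$, then $f\cong T_a$.
\end{lem}

\begin{proof}
By (S1), $\hat\zeta_m=\lim_n\pi_m\cdots\pi_{n-1}\zeta_n$ exists a.e., and a.e.\ it equals $\zeta_m$ for large $m$. Define $\hat\eta_m$ likewise. By (S2) the sequences $(\hat\zeta_m)$ and $(\hat\eta_m)$ have the same law. By (S4) they identify $X$ and $M$ with the same probability space. By (S3), $\hat\zeta_m\circ T_a$ is the limit in measure of $\pi_m\cdots\pi_{n-1}(\hat\zeta_n+1)$. The same formula holds for $\hat\eta_m\circ f$, so the identification conjugates $T_a$ to $f$.
\end{proof}

\subsection{Permuting cells}
We need a quantitative form of a standard step. The quarter turns in the proof are similar to those of \cite{FS05}.

\begin{lem}\label{cells}
Let $q,m\ge2$ and $0<\delta<1/2$. Divide $\T\times[0,1]^{d-1}$ into a grid of $qm\times m\times\dots\times m$ congruent cells. Let $\varpi$ be a permutation of the cells that commutes with rotation by $1/q$. There is a volume-preserving diffeomorphism $h$, commuting with this rotation and equal to the identity near the boundary, that maps each cell $Q$ into $\varpi(Q)$ outside a set of total measure $\delta$. Moreover
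\[
\log\|h\|_{C^k}\le C_k\big(\delta^{-1}\log(qm)\big)^{C_k}.
\]
\end{lem}

\begin{proof}
For small $\varepsilon$, let $j=\lceil1/\varepsilon\rceil$ and $\mathcal N=(x_1^{2j}+x_2^{2j})^{1/j}$ on $[-1,1]^d$. This function is homogeneous of degree two. So all nontrivial orbits of its Hamiltonian flow in the $(x_1,x_2)$-plane have the same period, which is at most $4$. By symmetry, flowing for a quarter of the period is a quarter turn.

Multiply this flow time by a cutoff in $\mathcal N,x_3,\dots,x_d$ that vanishes for $\mathcal N\notin[\varepsilon,1-\varepsilon]$ and near the other faces. The time is constant on orbits, so we get a compactly supported volume-preserving diffeomorphism. It is the quarter turn outside measure $O(\varepsilon)$. By Gronwall's inequality its $C^k$ norm is at most $\exp(\varepsilon^{-C_k})$. A \emph{round} consists of affinely rescaled copies of this map in disjoint boxes of $[0,1/q]\times[0,1]^{d-1}$, repeated periodically.

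Write the coordinates as $(\theta,r,y)$. A \emph{slab} is a part of this fundamental domain cut out by an interval of $r$. Turning each slab of thickness $1/m$ in the $(\theta,r)$-plane converts the subdivision in $\theta$ into a subdivision in $r$. Repeat this in the thinner slabs for each coordinate of $y$. After $d-1$ rounds the cells have become the $m^d$ slabs of thickness $m^{-d}$. Now $\varpi$ is a permutation of slabs, followed by a shift of each slab by a multiple of $1/q$. The shifts are realized, outside measure $O(\varepsilon)$, by adding to $\theta$ a smoothed step function of $(r,y)$.

Two rounds reverse the order of the slabs in any family of disjoint blocks of consecutive slabs. A string of $N$ zeros and ones is sorted by $\lceil\log_2N\rceil$ such parallel reversals: sort both halves simultaneously, then reverse the middle block $1\cdots10\cdots0$. To realize any permutation, use this to separate the slabs destined for the two halves, and continue in both halves simultaneously. So $O(\log^2m)$ rounds suffice. Take $\varepsilon=\delta/(C\log^2m)$, add the errors, and apply \eqref{chain}, appending one factor at a time on the right.
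\end{proof}

\subsection{Charts and twist maps}
Our model at stage $n$ is $V_n=\T\times B_n$, where $B_n=[0,\bar r_n]\times[0,1]^{d-2}$. It has coordinates $(\theta,r,y)$ and Lebesgue measure. We use primes for the coordinates of $V_{n+1}$.

We construct embeddings $\iota_n:V_n\to M$ with constant Jacobians and increasing images whose volumes tend to one. The maps $j_n=\iota_{n+1}^{-1}\iota_n$ will satisfy
\begin{equation}\label{charts}
\log\|\iota_{n+1}\|_{C^k}+\log\|j_n\|_{C^k}=O_k(L_n).
\end{equation}
Both $1-\bar r_n$ and $V_{n+1}\setminus j_nV_n$ will be negligible. Fix a $1$-periodic function $\chi_n$ with $\chi_n(r)=r$ on $[\delta_n/4,1-\delta_n/4]$ and $|\chi_n'|\le C/\delta_n$.

\medskip\noindent\emph{The case $M=\T^2$.}
By Moser's theorem we may assume that $\lambda$ is Lebesgue measure. Let $\bar r_n=1$ and glue the ends of $B_n$, so that $V_n=\T^2$. Put
\[
b_n=q_{n-1},\qquad\bar v=1,\qquad\alpha_n=(1+1/q_n)/b_n.
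\]
Then $\alpha_nq_n$ is an integer. On the universal cover of $V_{n+1}$ introduce coordinates $(e,r)$ by
\[
(\theta',r')=(b_ne+r/q_n,\ q_ne).
\]
The vectors $(e,r)=(1,0)$ and $(-\alpha_n,1)$ correspond to $(b_n,q_n)$ and $(-1,-\alpha_nq_n)$, which form a basis of $\Z^2$. Therefore the map given in these coordinates by
\[
j_n(\theta,r)=\big(\theta-\alpha_n(r-\chi_n(r)),\ r\big)
\]
is an area-preserving diffeomorphism $V_n\to V_{n+1}$. It conjugates $\theta\mapsto\theta+\alpha_n$ to $r\mapsto r+1$. Put $\iota_1=\mathrm{id}$ and $\iota_{n+1}=\iota_nj_n^{-1}$.

\medskip\noindent\emph{The case $d\ge3$.}
Put $b_n=1$, $\bar v=0$ and $\alpha_n=1$. We will arrange that
\begin{equation}\label{nested}
j_n(\theta,r,y)=(r,\kappa_n(\theta,y))\in\T\times B_{n+1},
\end{equation}
where the image of $\kappa_n$ stays at distance at least $3\delta_{n+1}$ from $\partial B_{n+1}$. In this case we set $(e,r)=(r',\theta')$.

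We first need a planar embedding. Let $1/2\le R<R+\varepsilon<1$. For some $L$ there is an area-preserving embedding
\[
(\R/L\Z)\times[-R,R]\longrightarrow(-R-\varepsilon,R+\varepsilon)^2
\]
that is the identity on $[-R,R]^2$ and has $C^k$ norms polynomial in $1/\varepsilon$. To build it, take a simple closed unit-speed curve with $\mathbf c(s)=(s,0)$ for $|s|\le R+\varepsilon/4$. Let it return along the middle of the frame between the two squares, with four corners rounded at scale $\varepsilon$. Let $\mathbf n$ be its normal and $\varkappa$ its curvature. The map
\[
(s,v)\mapsto\mathbf c(s)+\rho\,\mathbf n(s),\qquad\text{where }\rho-\varkappa(s)\rho^2/2=v,
\]
preserves area. It is injective for $|v|\le c\varepsilon$ and is the identity for $|s|\le R+\varepsilon/4$. Precompose it with $(x,y)\mapsto(\varphi(x),y/\varphi'(x))$. Here $\varphi$ is a diffeomorphism of circles with $\varphi(x)=x$ on $[-R,R]$, with $\varphi'\ge1$, and with $\varphi'=1/(c\varepsilon)$ wherever $\varphi\notin[-R-\varepsilon/8,R+\varepsilon/8]$. This gives the embedding. Comparing areas shows that $L=2R+O(\varepsilon)$.

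The complement of the cut locus of a point in $M$ has full measure and is diffeomorphic to $\R^d$. Two volume forms on $\R^d$ with the same finite mass are diffeomorphic \cite{GS79}. So there is an embedding $\iota:(-1,1)^d\to M$ with constant Jacobian and conull image. Choose $R_n\uparrow1$ with $R_0\ge1/2$ and $\varepsilon_n=R_{n+1}-R_n\ge100\delta_n$. Let the convergence be so slow that the $C^k$ norm of $\iota$ on $[-R_{n+1},R_{n+1}]^d$ is $O_k(n)$.

We define tubes in the cube inductively, the $n$th inside $[-R_n,R_n]^d$. Each is the product of an annulus in a coordinate plane with intervals in the other $d-2\ge1$ coordinates. One of these intervals is designated as its $r$-direction. To get the $(n+1)$st tube, use the planar embedding with $R=R_n+\varepsilon_n/2$ and $\varepsilon=\varepsilon_n/2$, and multiply by $[-R,R]^{d-2}$. Choose the plane so that its first axis is the $r$-direction of the $n$th tube (arbitrarily for $n=0$).

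The new tube contains $[-R_n,R_n]^d$, and there its circles run straight in the old $r$-direction. Parametrize each tube by $V_n$, rescaling each parameter affinely. Let $\bar r_n$ be the length of the $r$-interval of the $n$th tube divided by the length $L$ of the next. Composing with $\iota$ gives $\iota_n$. With a suitable origin for $\theta'$ we obtain \eqref{charts} and \eqref{nested}. The two errors required to be negligible are $O(\varepsilon_{n-1}+\varepsilon_n)$.

\medskip\noindent\emph{The twist maps.}
In both cases write $\delta=\delta_n$. The \emph{core} of $B_n$ is the set of points at distance at least $2\delta$ from its boundary. Choose a smoothed step function $v^0(r)$ with values in $[1-2/q_{n-1},1]$ such that, for $r=(i+x)/N_n$,
\[
v^0(r)=\begin{cases}q_n/q_{n,i},&x\in[4\delta,1-4\delta],\\ q_n/(q_{n,i}+b_n),&x\in[\delta,3\delta]\cup[1-3\delta,1-\delta].\end{cases}
\]
Denote the first interval of $r$ by $I_i$, and call the other two its \emph{flanks}.

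Let $\vartheta_1(r)\vartheta_2(y)$ be a product of cutoffs, equal to $1$ on the core and to $0$ within $\delta$ of the boundary. Let $\vartheta_3(r)$ be a bump of integral one supported in $(\delta,2\delta)$. Define
\begin{gather*}
v_n=\bar v+\vartheta_2\Big(\vartheta_1(v^0-\bar v)-\vartheta_3\int\vartheta_1(v^0-\bar v)\,dr\Big),\qquad\psi_n=\frac{1+v_n/q_n}{b_n},\\
\Theta_n(\theta,r,y)=(\theta+\psi_n(r,y),r,y).
\end{gather*}
The function $v_n$ is $(n-1)$-tame. The function $\psi_n-\alpha_n$ vanishes near $\partial B_n$ and has zero integral in $r$ for every $y$. For $d\ge3$, $\Theta_n$ is the identity near $\partial V_n$.

For each $i$ with $[i/N_n,(i+1)/N_n]\subset[3\delta,\bar r_n-3\delta]$, define the \emph{plateau}
\[
A_{n,i}=\T\times I_i\times[3\delta,1-3\delta]^{d-2}.
\]
The plateaus have equal measures and cover all but a negligible part of $V_n$. On $A_{n,i}$ the map $\Theta_n$ is the rotation by $p/q$, where $q=q_{n,i}=b_np-1$. So it has period exactly $q_{n,i}$ there.

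A \emph{code} at stage $n$ is an $n$-regular state-valued map $P$ on $V_n$ such that $P\circ\Theta_n=P+1$, states of type $i$ occur only on $A_{n,i}$, and the law of $P$ differs negligibly from $\mathsf m_n$.

\subsection{The inductive step}
Write $\delta=\delta_n$, $b=b_n$, $\alpha=\alpha_n$ and $\beta=1/q_{n+1}$. We compare both $\Theta_n$ and $\Theta_{n+1}$ with the translation
\[
\tau(\theta,r,y)=(\theta+\alpha,r+\beta,y)\quad\text{on}\quad U=\{\delta/2\le r\le\bar r_n-\delta/2\}\subset V_n .
\]
Number the names in $\sW_{n+1}$, and define on $U$
\[
S=r/\beta,\qquad c=(\theta-\alpha S)\bmod1\in[0,1),\qquad t=\lfloor S+bc\rfloor,\qquad\sw=\lfloor|\sW_{n+1}|c\rfloor .
\]
Thus $\tau$ fixes $c$ and $\sw$, and adds one to $S$ and $t$. Let $R_0$ be the map $r\mapsto r+1$ of $V_{n+1}$ in the coordinates $(e,r,y')$. It is the identity when $d\ge3$.

\begin{prop}\label{closing}
There is an $n$-tame volume-preserving diffeomorphism $E_n$ of $V_{n+1}$, equal to the identity near the boundary if $d\ge3$, and there is a code $P_{n+1}$, both independent of $a$, such that:
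\begin{enumerate}
\item[(i)] $\widetilde\Theta=E_n\Theta_{n+1}E_n^{-1}$ is $n$-close to $R_0$, and $\widetilde\Theta j_n=j_n\tau$ on $U$;
\item[(ii)] for $x\in U$ outside a negligible set, $P_{n+1}(E_n^{-1}j_nx)$ has the form $(j,\sw(x),t(x))$.
\end{enumerate}
\end{prop}

\begin{proof}
In both cases $\Theta_{n+1}$ is the map $r\mapsto r+1+\beta v$, where $v=v_{n+1}$ is viewed as a function of $(e,y')$. We choose an $n$-tame function $\Upsilon(e,y')$ as follows. For $d=2$, it is a primitive of $v-1$; it is $1/q_n$-periodic because $v$ has mean one. For $d\ge3$, it satisfies $\partial_e\Upsilon=v-1$ on the core and is cut off near the boundary. In both cases we can have $|\Upsilon|+|\partial_e\Upsilon|\le C/(q_n\delta)$.

Define $E_n(e,r,y')=(\tilde e,\tilde r,y')$ by
\[
r=\tilde r+\chi_n(\tilde r)\,\partial_e\Upsilon(e,y'),\qquad\tilde e=e+\chi_n'(\tilde r)\,\Upsilon(e,y').
\]
The maps $(e,\tilde r)\mapsto(e,r)$ and $(e,\tilde r)\mapsto(\tilde e,\tilde r)$ each change one coordinate, and they have the same Jacobian $1+\chi_n'\partial_e\Upsilon\in[1/2,3/2]$. So $E_n$ is an $n$-tame volume-preserving diffeomorphism. It commutes with $R_0$. For $d=2$ it also commutes with $e\mapsto e+1/q_n$, so it descends to the torus.

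Since $\Theta_{n+1}$ is $n$-close to $R_0$, so is $\widetilde\Theta$. On a neighborhood of $E_n^{-1}j_nU$ we have $\tilde r=r/v$ and $\tilde e=e+\Upsilon$. There the step $\beta v$ in $r$ becomes the step $\beta$ in $\tilde r$. This proves (i).

On $A_{n+1,j}$, the coordinate $r\bmod1$ advances by $1/q_{n+1,j}$ at each step, so it goes once around the circle in one period. Hence each orbit meets $E_n^{-1}j_nU$ in the image of a single $\tau$-orbit segment, or not at all. On such a segment define $P_{n+1}$ by the formula in (ii). Extend it to the orbit by $P_{n+1}\circ\Theta_{n+1}=P_{n+1}+1$, and put $P_{n+1}=*$ elsewhere. The formulas for $\sw$ and $t$, with the bounds on $E_n$ and $j_n$, show that $P_{n+1}$ is $(n+1)$-regular.

It remains to find its law. Given the type and the name, the time is uniform by equivariance. The type is uniform up to a negligible error, since $E_n^{-1}j_nU$ has negligible complement. Now consider a set $\{t=t_0\}$ in the middle of $U$. On it $c$, the fractional part of $S+bc$, and $y$ are independent and uniform. For $d\ge3$ the type is a function of $y$ and of $\theta=S+c\bmod 1$. For $d=2$ it is a function of
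\[
q_n\theta=\alpha q_n(S+bc)-c\pmod1 .
\]
In both cases it is independent of $c$. So the name is uniform given the type.
\end{proof}

Take $P_1\equiv*$. The next proposition is the only place where $a$ enters the smooth construction. In Step 2 a shear is switched on and off along the orbits by small perturbations. A related idea underlies \cite{BGH}.

\begin{prop}\label{passage}
There is a volume-preserving diffeomorphism $D_n$ of $V_n$, equal to the identity within $\delta$ of $\T\times\partial B_n$ and depending on $a$ only through $\pi_n$, such that:
\begin{enumerate}
\item[(i)] $D_n\tau D_n^{-1}$ is $n$-close to $\Theta_n$ on $U$;
\item[(ii)] $\log\|D_n\|_{C^k}=O_k(L_{n+1})$;
\item[(iii)] for $x$ outside a negligible set, $P_n(D_nx)=\pi_n(\sw(x),t(x))$, and $D_nx$ lies in a set of diameter at most $\exp(-L_n^2)$ that depends only on $(\sw(x),t(x))$.
\end{enumerate}
\end{prop}

\begin{proof}
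We construct $D_n$ as a product $h\Sigma\Psi$.

\emph{Step 1: producing the twist.} Let
\[
\Sigma(\theta,r,y)=\Big(\theta+\beta^{-1}\int_0^r(\psi_n(\rho,y)-\alpha)\,d\rho,\ r,\ y\Big).
\]
This is the identity within $\delta$ of the boundary. The map $\Sigma\tau\Sigma^{-1}$ adds $\beta$ to $r$, and adds to $\theta$ the average of $\psi_n$ over $[r,r+\beta]$. So it is $n$-close to $\Theta_n$. In the core, over an interval on which $\psi_n$ is constant,
\begin{equation}\label{sigma}
\theta\circ\Sigma=c+\psi_nS+\text{const},
\end{equation}
and the constant does not depend on $y$.

\emph{Step 2: making $c$ and $t$ readable on each plateau.} Fix a plateau $A_{n,i}$. Put $q=q_{n,i}$, $p=(q+1)/b$, $q'=q+b$ and $p'=p+1$. Then $\psi_n=p/q$ over $I_i$, $\psi_n=p'/q'$ over the flanks, and $qp'-pq'=-1$. Let $\phi=q'c+p'S$. Modulo one this function is smooth and $\tau$-invariant.

Let $\mathcal K$ be $1$-periodic with $\mathcal K'(x)=x$ for $|x|\le1/2-\delta$. Let $\vartheta(r,y)$ be a product of two cutoffs. The first rises from $0$ to $1$ in the middle half of the left flank and returns to $0$ in the middle half of the right flank. The second is $1$ on $[3\delta,1-3\delta]^{d-2}$ and is supported in $[2\delta,1-2\delta]^{d-2}$. Let $\Psi$ be the time-one map of
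\[
\dot c=\partial_S\mathcal H,\qquad\dot S=-\partial_c\mathcal H,\qquad\mathcal H=\frac p{p'}\,\vartheta(\beta S,y)\,\mathcal K(\phi).
\]
We do this for all plateaus at once; the supports are disjoint. The map $\Psi$ preserves volume and moves $r$ by $O(\beta q_n)$, which is much less than the length of a flank.

Away from the middle halves of the flanks, $\Psi$ is a shear that preserves $\phi$ and commutes with $\tau$. On a flank, \eqref{sigma} shows that $\Sigma\Psi\Sigma^{-1}$ is generated, in the coordinates $(\theta,r)$, by the Hamiltonian
\[
\beta\,\frac p{p'}\,\vartheta(r,y)\,\mathcal K(q'\theta+\text{const}).
\]
This is $\beta$ times an $n$-tame function, so $\Sigma\Psi\Sigma^{-1}$ is $n$-close to the identity there. Hence $(\Sigma\Psi)\tau(\Sigma\Psi)^{-1}$ is $n$-close to $\Theta_n$ on all of $U$. The same descriptions show that $\Sigma\Psi$ satisfies the bound in (ii).

Let $m$ be the integer nearest to $\phi$. On the plateaus, outside a negligible set, $\mathcal K'(\phi)=\phi-m$ and $\Psi$ changes $qc+pS$ by $-(p/p')(\phi-m)$. The new value is $(pm-c)/p'$. So, for a constant $\theta_i$,
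\begin{equation}\label{read}
\theta\circ\Sigma\Psi=\theta_i+\frac{pm-c}{qp'}\pmod1 .
\end{equation}
Since $\gcd(p,qp')=1$, every $\theta\in\T$ has a unique expression $\theta_i+(p\hat m-\hat c)/(qp')$ with $\hat m\in[qp']$ and $\hat c\in[0,1)$. Define on $A_{n,i}$
\begin{gather*}
\hat\sw=\lfloor|\sW_{n+1}|\hat c\rfloor,\qquad\hat t=\lfloor\hat m/p'\rfloor,\qquad\hat l=\lfloor k_nr\rfloor,\\
P^*=\big(i,\ \bar\sw(\hat\sw,\hat l),\ \hat t-\bar o(\hat\sw,\hat l)\big),
\end{gather*}
and put $P^*=*$ off the plateaus.

Rotation by $p/q$ fixes $\hat c$ and adds $p'$ to $\hat m$, so $P^*\circ\Theta_n=P^*+1$. The variables $\hat\sw,\hat t,\hat l$ are independent. The first two are uniform, and $\hat l$ is uniform among the runs of type $i$ up to an error $O(\delta)$. They are step functions with an $n$-tame number of steps. Thus $P^*$ is a code.

Since $\phi=p'(S+bc)-c$, we have $|m/p'-(S+bc)|\le2/p'$. Also
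\[
k_n\,r(\Sigma\Psi x)-t(x)/\ell_n=O(k_n/\ell_n).
\]
Together with \eqref{read}, these show that outside a negligible set the values of $\hat\sw,\hat t,\hat l$ at $\Sigma\Psi x$ are $\sw(x)$, $t(x)\bmod q$ and $\lfloor t(x)/\ell_n\rfloor$. For such $x$,
\begin{equation}\label{star}
P^*(\Sigma\Psi x)=\pi_n(\sw(x),t(x)).
\end{equation}

\emph{Step 3: carrying $P^*$ to $P_n$.} Divide each plateau into a grid as in Lemma \ref{cells}, rescaled affinely. Let $\mathcal G$ be the set of all cells. We take their diameters below $\exp(-L_n^2)$ and below the regularity radius of $P_n$, with $|\mathcal G|$ $n$-tame.

For a state $\sigma\ne*$, let $\mathcal G_\sigma$ be the set of cells on which $P_n\equiv\sigma$. Number each $\mathcal G_\sigma$ so that $\Theta_n:\mathcal G_\sigma\to\mathcal G_{\sigma+1}$ preserves the numbering. Put $m'=2^nk_n|\mathcal G|$. If $P^*(x)=\sigma$ and $\mathcal G_\sigma\ne\emptyset$, let $\Pi(x)$ be the cell of $\mathcal G_\sigma$ with number $\lfloor m'r\rfloor\bmod|\mathcal G_\sigma|$. The map $\Pi$ is $n$-regular and commutes with $\Theta_n$.

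On each line in the $r$-direction, $P^*$ has $O(k_n)$ jumps. So $\Pi$ shares each set $\{P^*=\sigma\}$ equally among the cells of $\mathcal G_\sigma$, with total error $O(2^{-n})$. The laws of $P^*$ and $P_n$ differ negligibly. Therefore
\[
\sum_{Q\in\mathcal G}\big|\operatorname{vol}(\Pi^{-1}Q)-\operatorname{vol}(Q)\big|\quad\text{is negligible.}
\]

Refine the grids by an $n$-tame factor, so that $\Pi$ is constant on all fine cells outside a negligible set. Take one $Q$ from each $\Theta_n$-orbit in $\mathcal G$. Pair as many as possible of the fine cells on which $\Pi\equiv Q$ with fine cells inside $Q$. The rotation acts freely on the cells of each plateau, so this pairing extends to a permutation of the fine cells that commutes with it.

Apply Lemma \ref{cells} on each plateau. We get an $n$-tame map $h$, commuting with $\Theta_n$, such that $h(x)\in\Pi(x)$ outside a negligible set. Then $D_n=h\Sigma\Psi$ satisfies (i) and (ii). The first part of (iii) follows from \eqref{star}. For the second part, $r(\Sigma\Psi x)=\beta t(x)+O(\beta q_n)$, and $m'\beta q_n$ is negligible. So outside a negligible set $\lfloor m'r(\Sigma\Psi x)\rfloor=\lfloor m'\beta t(x)\rfloor$, and the cell $\Pi(\Sigma\Psi x)$ depends only on $(\sw(x),t(x))$.
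\end{proof}

\subsection{Proof of Theorem \ref{smooth}}
For a diffeomorphism $F$ of $V_n$ write $\widehat F=j_nFj_n^{-1}$. When $d\ge3$, all our maps are the identity near the boundary, and we extend them by the identity. Define
\[
H_1=\mathrm{id},\qquad H_{n+1}=\widehat H_n\widehat D_nE_n,\qquad f_n=(\iota_nH_n)\,\Theta_n\,(\iota_nH_n)^{-1}\in\mathrm{Diff}^\infty(M,\lambda).
\]
By \eqref{chain}, $\log\|H_{n+1}\|_{C^k}\le C_k(\log\|H_n\|_{C^k}+L_{n+1})$. Since $L_{n+1}/L_n\to\infty$, this gives
\begin{equation}\label{H}
\log\|H_n\|_{C^k}=O_k(L_n).
\end{equation}

\emph{Convergence.} The chart $\iota_{n+1}\widehat H_n$ is $n$-tame by \eqref{charts} and \eqref{H}. In this chart $f_n$ is $\widehat\Theta_n$ and $f_{n+1}$ is $\widehat D_n\widetilde\Theta\widehat D_n^{-1}$. On $j_nU$ these maps are $n$-close, by part (i) of Propositions \ref{closing} and \ref{passage}. Off $j_nU$ they equal $R_0$ and $\widetilde\Theta$, which are also $n$-close. So $f_{n+1}$ is $n$-close to $f_n$. The maps $f_n$ preserve volume, so their inverses converge along with them. Let $f\in\mathrm{Diff}^\infty(M,\lambda)$ be the limit. For each $k$, the $C^k$ distance from $f_n$ to $f$ is $O(q_{n+1}^{-1/2})$.

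\emph{Borel dependence.} There are finitely many possibilities for $\pi_n$. Fix one choice of $D_n$ for each. Then $f_n$ is a function of $\pi_1,\dots,\pi_{n-1}$, hence a Borel function of $a$. So is the pointwise limit $f$.

\emph{Isomorphism with $T_a$.} Put $\eta_n=P_n\circ(\iota_nH_n)^{-1}$ on $\iota_nV_n$, and $\eta_n=*$ elsewhere. We check the hypotheses of Lemma \ref{criterion}. Outside $\iota_{n+1}V_{n+1}$, both $\eta_n$ and $\eta_{n+1}$ equal $*$. Inside it, all but a negligible set of points have the form
\[
\iota_{n+1}H_{n+1}(E_n^{-1}j_nx)=\iota_nH_n(D_nx),\qquad x\in U.
\]
So Propositions \ref{closing}(ii) and \ref{passage}(iii) give (S1). With \eqref{H} they also show that, off a set of measure $o(1)$, the value of $\eta_{n+1}$ locates a point to within $\exp(O(L_n)-L_n^2)$. This gives (S4). Property (S2) holds because $P_n$ is a code and $\lambda(\iota_nV_n)\to1$. Finally, $\eta_n\circ f_n=\eta_n+1$. The distance from $f$ to $f_n$ is eventually smaller than the reciprocal of any $n$-tame sequence, so regularity of $P_n$ gives (S3). Hence $f\cong T_a$.

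\emph{Entropy.} The derivative of $\Theta_n^k$ grows linearly in $k$, so $\|Df_n^k\|\le k\exp(O(L_n))$. The $f_n$ are bounded in $C^2$, so the $C^1$ distance between $f^k$ and $f_n^k$ is at most $C^kq_{n+1}^{-1/2}$. For $k=\lceil L_n^2\rceil$ this distance tends to zero, and therefore $k^{-1}\log\|Df^k\|\to0$ along these $k$. The standard bound $h_{\rm top}(f)\le(d/k)\log^+\|Df^k\|$ now gives $h_{\rm top}(f)=0$. \qed

\end{document}
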